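\documentclass[12pt]{article}
\usepackage{latexsym,amsmath,amssymb}
\newenvironment{demo}[1]{\par\smallskip\begin{trivlist}\item[]{\it #1}\ }{\end{trivlist}\par\smallskip}
\newcommand{\Proof}{\begin{demo}{Proof.}}
\newcommand{\QED}{\ \rule{0.5ex}{1.8ex}\end{demo}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\cH}{{\cal H}}
\newcommand{\cK}{{\cal K}}
\newcommand{\cE}{{\cal E}}
\newcommand{\cG}{{\cal G}}
\newcommand{\cL}{{\cal L}}
\newcommand{\cC}{{\cal C}}

\begin{document}
\title{The Eyring--Kramers law for rough differential equations driven by fractional Brownian motion}
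\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}{\bf Abstract}\end{center}
We find the sharp rate at which the solution of a rough differential equation, driven by a small fractional Brownian motion, escapes from a stable equilibrium over a saddle. The Hurst parameter is any $H>1/4$, or any $H>0$ for additive noise, and the drift need not be a gradient. If the optimal escape path is unique and non-degenerate up to time shifts, then the exit time multiplied by $K\exp(-V/\ve^2)$ converges in law to a standard exponential variable. The prefactor $K$ is given by a regularized determinant. The proof rests on a stochastic Taylor-like expansion on the whole time axis.

\section{Introduction and the main result}

Let $b:\R^m\to\R^m$ and $\sigma:\R^m\to L(\R^d,\R^m)$ be of class $C_b^\infty$, and let $w$ be a $d$-dimensional fractional Brownian motion with Hurst parameter $H$. We study the equation
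\begin{equation}\label{rde}
dY^{(\ve)}_t=b(Y^{(\ve)}_t)\,dt+\sigma(Y^{(\ve)}_t)\,\ve\,dW_t,\qquad Y^{(\ve)}_0=x .
\end{equation}
Two cases are treated together. Either $1/4<H<1$ and $W$ is the rough path lying above $w$, or $\sigma$ is constant, $0<H<1$ and $W=w$. For $H=1/2$, (\ref{rde}) is a Stratonovich equation.

On a fixed time interval, the limit $\ve\searrow0$ is well understood. Inahama \cite{in1} expanded the It\^o map around a path of finite $q$-variation, for arbitrary roughness. With this expansion, the Laplace asymptotics of Azencott \cite{az} and Ben Arous \cite{ba} were carried over to fractional noise in \cite{in2}; see \cite{ik} for Brownian rough paths.

The best known effect of a small noise, however, takes an exponentially long time. Let $H=1/2$, $\sigma={\rm Id}$ and $b=-\nabla U$. The Eyring--Kramers law \cite{kr} says that the solution leaves a local minimum $o$ of $U$ over a saddle $z$ at the rate
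\begin{equation}\label{kramers}
\frac{|\lambda|}{2\pi}\sqrt{\frac{\det\nabla^2U(o)}{|\det\nabla^2U(z)|}}\;
\exp\Bigl(-\frac{2(U(z)-U(o))}{\ve^2}\Bigr),
\end{equation}
where $\lambda$ is the negative eigenvalue of $\nabla^2U(z)$. Proofs of (\ref{kramers}) use the generator and the Markov property, and neither is available when $H\ne1/2$. Our aim is the corresponding law for (\ref{rde}).

Let $D\subset\R^m$ be open and set $\tau_\ve=\inf\{t\ge0\mid Y^{(\ve)}_t\notin D\}$. Throughout, $o\in D$ is a zero of $b$ at which all eigenvalues of $\nabla b$ have negative real part. We also assume throughout that the forward orbit of $x$ under $b$ stays in $D$ and tends to $o$.

We index $w$ by $\R$. Let $(\cH,\|\cdot\|)$ be its Cameron--Martin space and let $(\theta_th)_s=h_{t+s}-h_t$ be the time shift. For $h\in\cH$ there is a unique solution $y^h$ of
\[
dy_t=b(y_t)\,dt+\sigma(y_t)\,dh_t\quad(t\in\R),\qquad \lim_{t\to-\infty}y_t=o
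\]
(Lemma \ref{lem.stable}). The escape set and the escape cost are
\[
\cE=\{h\mid \text{$y^h$ leaves $D$, or does not tend to $o$ as $t\to+\infty$}\},\qquad
V=\inf_{h\in\cE}\tfrac12\|h\|^2 .
\]
Our conditions are the following.

\medskip\noindent
{\bf (H1):} The matrix $\sigma(o)$ has rank $m$. There is a hyperbolic zero $z\in D$ of $b$ with one-dimensional unstable manifold. One branch of this manifold stays in $D$ and tends to $o$, and the other leaves $\overline D$.

\medskip\noindent
{\bf (H2):} The infimum $V$ is attained at some $\gamma\in\cE$, and only at the shifts $\theta_t\gamma$. The path $y^\gamma$, called the instanton, stays in $D$ and tends to $z$ as $t\to+\infty$.

\medskip
We will show that $\partial\cE$ is then a smooth hypersurface of $\cH$ near $\gamma$, and that $\zeta=\frac{d}{dt}\theta_t\gamma|_{t=0}$ exists in $\cH$. The Hessian at $\gamma$ of the restriction of $\frac12\|\cdot\|^2$ to $\partial\cE$ is non-negative and differs from the identity by a compact operator. Its kernel contains $\zeta\neq0$.

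\medskip\noindent
{\bf (H3):} The kernel of this Hessian is one-dimensional.

\medskip
Conditions (H2) and (H3) are the usual uniqueness and non-degeneracy assumptions of the Laplace method, taken modulo time shifts. Denote the non-zero eigenvalues of the Hessian by $1-a_j$ $(j\ge1)$.

\begin{thm}\label{thm.main}
Assume {\rm (H1)--(H3)}. Then $\sum_ja_j^2<\infty$ and, for every $t\ge0$,
\[
\lim_{\ve\searrow0}\PP\bigl(Ke^{-V/\ve^2}\tau_\ve>t\bigr)=e^{-t},
\]
where
\begin{equation}\label{K}
K=\frac{\|\zeta\|}{2\pi\|\gamma\|}\;e^{c_0}\prod_{j\ge1}\bigl((1-a_j)e^{a_j}\bigr)^{-1/2}\in(0,\infty).
\end{equation}
The constant $c_0$, defined in (\ref{c0}), is the mean of the second order term of the Taylor-like expansion around $\gamma$. If $\sigma$ is constant, then $\sum_j|a_j|<\infty$ and
\begin{equation}\label{Kadd}
K=\frac{\|\zeta\|}{2\pi\|\gamma\|}\prod_{j\ge1}(1-a_j)^{-1/2}.
\end{equation}
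\end{thm}

The method also gives the exponent of the exit time in the setting of Freidlin and Wentzell. Here no uniqueness or non-degeneracy is needed.

\begin{thm}\label{thm.FW}
Suppose that $D$ is bounded, $\partial D=\partial\overline D$, $\sigma$ has rank $m$ on $\overline D$, and every orbit of $b$ starting in $\overline D$ tends to $o$. Then $\ve^2\log\tau_\ve\to V$ in probability.
\end{thm}

For $H=1/2$, the exponent is due to Freidlin and Wentzell \cite{fw} and the exponential law to Day \cite{day}. For a proof of (\ref{kramers}), see Bovier, Eckhoff, Gayrard and Klein \cite{begk}. Non-reversible versions were proved in \cite{lms,ls,lmn} for drifts built from a smooth potential. Bouchet and Reygner \cite{br} derived a general formula heuristically, assuming a smooth quasi-potential. According to Maier and Stein \cite{ms}, that smoothness generically fails at the saddle.

For $H\ne1/2$, Pickands' theory \cite{pi} gives sharp level crossing rates when the solution is itself Gaussian, and concentration bounds for nonlinear equations are in \cite{ekn}. Physicists have computed prefactors by formal expansions around instantons; see \cite{lm} for coloured noise and \cite{hl} for non-gradient drifts. To our knowledge, the following features of Theorem \ref{thm.main} are new.
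\begin{enumerate}
\item It gives a sharp escape rate for nonlinear equations with fractional noise, including multiplicative noise with $1/4<H\le1/3$.
\item The limit law is exponential and the prefactor is independent of $\ve$, even for $H>1/2$, where the correlations of the noise are not integrable.
\item No invariant measure and no regularity of a quasi-potential is used. In this generality the result appears to be new for $H=1/2$ as well.
\end{enumerate}

The paper is arranged in the following way. Section 2 introduces rough paths on $\R$ and proves two lemmas that replace the Markov property. In Section 3 we construct and expand a function $\Theta$ of the noise, whose sign decides whether an attempt to escape succeeds. In Section 4 we compute the frequency of successful attempts. Section 5 proves both theorems. In Section 6 we verify (H2) and (H3) for gradient systems when $H$ is close to $1/2$.

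\begin{remark}
Several ideas are borrowed. The function $\Theta$ is a rough path version of the jump function in Lin's method \cite{lin}. The treatment of its second order term follows the pattern of \cite{ba,in2}. Rice's formula was combined with the Laplace method in finite dimensions by Breitung \cite{bre}.

Theorem \ref{thm.main} concerns the law of $\tau_\ve$. We make no claim about its mean, which may be dominated by other wells inside $D$.
\end{remark}

\section{Rough paths on the real line}

\subsection{Definition}

Let $H>1/4$. Fix $p>\max(2,1/H)$ and $q\in(1,2)$ with $q>(H+1/2)^{-1}$ and $1/p+1/q>1$. A {\it rough path} $X$ will be a geometric rough path over $\R^d$ of roughness $p$, indexed by $\R$. For an interval $I$, set
\[
|X|_I=\sup_{J\subset I,\ |J|\le1}\ \sum_{i=1}^{[p]}\|X^i\|^{1/i}_{p/i,J},\qquad
|X|=|X|_\R,\qquad
|X|_*=\sup_{n\in{\mathbb Z}}\frac{|X|_{[n,n+1]}}{1+|n|},
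\]
where $J$ runs over intervals and $\|\cdot\|_{r,J}$ is the $r$-variation on $J$. For $L\in{\mathbb N}$, the rough path $X^{[L]}$ has the increments of $X$ in $[-L,L]$ and is constant outside.

For a continuous path $k$ with $k_0=0$, set $[k]_I=\sup_{J\subset I,|J|\le1}\|k\|_{q,J}$. Let $\cK$ be the Banach space of those $k$ with $[k]:=[k]_\R<\infty$ and $[k]_{[t,t+1]}\to0$ as $|t|\to\infty$. Dilation by $s\in\R$ followed by Young translation by $k\in\cK$ gives a rough path $sX+k$ \cite[Section 2]{in1}, and
\begin{equation}\label{tri}
|sX+k|_I\le C(|s|\,|X|_I+[k]_I).
\end{equation}
The positive constants $C,c$ may change at each occurrence.

When $\sigma$ is constant we use a simpler convention, valid for all $H$. A rough path is then just a continuous path, and the oscillation on $J$ replaces all variation norms. Everything below applies to both cases.

The norm of $\cH$ is given by $\|h\|^2=c_H\int|\xi|^{2H-1}|\widehat{h'}(\xi)|^2d\xi$. Hence $\theta_t$ is a strongly continuous orthogonal group, which tends weakly to $0$ as $|t|\to\infty$. Restriction to $[0,1]$ is compact from $\cH$ to the space of paths of finite $q$-variation, by \cite{fv1} and interpolation. It follows that $\cH\subset\cK$ continuously, and that $|k_j|_*\to0$ if $k_j\to0$ weakly in $\cH$.

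We write $\la k,w\ra$ for the Wiener integral of $k\in\cH$. Call $g\in\cH$ {\it local} if $\la g,h\ra=-\int\varphi'\cdot h\,dt$ for some $\varphi\in C_c^\infty(\R,\R^d)$. Local vectors are dense. For local $g$, this formula defines $\la g,\theta_tX\ra$ for every path or rough path $X$, as a smooth function of $t$.

Along a fixed sequence of mollifiers, the lifts of the mollified $w$ converge almost surely on every bounded interval to a rough path $W=W(w)$ \cite[Chapter 15]{fv}. The set where they converge is invariant under $w\mapsto\theta_tw$ and $w\mapsto sw+h$ $(h\in\cH)$. On this set,
\[
W(\theta_tw)=\theta_tW(w),\qquad W(sw+h)=sW(w)+h .
\]
Stationarity and the Fernique estimate for $W$ \cite[Chapter 15]{fv} give
\begin{equation}\label{fern}
\PP(|W|_{[-L,L]}>r)\le CLe^{-cr^2},\qquad \PP(|W|_*>r)\le Ce^{-cr^2}.
\end{equation}
For the standard facts on Gaussian measures used below, see \cite{bog}.

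A {\it solution driven by $X$} is a solution of $dY=b(Y)dt+\sigma(Y)dX$. Let $\Phi(v,X)$ be its value at time $1$ when $Y_0=v$. We will use the following known property of the It\^o map.

\begin{prop}\label{prop.ito}
For each $X$, the solution driven by $sX+k$ and starting at $v$ is a $C^\infty$ function of $(v,s,k)\in\R^m\times\R\times\cK$ with values in $C([0,1],\R^m)$. Each derivative of positive order is bounded in terms of an upper bound for $|s|+|X|_{[0,1]}+[k]_{[0,1]}$. The matrix $\partial_v\Phi$ is invertible.
\end{prop}

This is contained in \cite[Chapter 11]{fv}, with $s$ regarded as an extra coordinate; the bounds hold because the derivatives solve linear equations. The Taylor coefficients in $s$ are those estimated in \cite[Section 4]{in1}.

\subsection{Preliminary lemmas}

Conditions (H1)--(H3) are not used in this subsection.

\begin{lem}\label{lem.stable}
There are $a>0$ and a compact neighbourhood $B\subset D$ of $o$ with the following properties.

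\noindent{\rm (1)} Let $Y,\hat Y$ be solutions driven by $X$, with $|X|_{[s,t]}\le a$ and $Y_s,\hat Y_s\in B$. Then $Y$ stays in $D$ on $[s,t]$ and in $B$ on $[s+1,t]$, and $|Y_t-\hat Y_t|\le Ce^{-c(t-s)}$.

\noindent{\rm (2)} For $h\in\cK$, exactly one solution $y^h$ driven by $h$ lies in $B$ at all sufficiently negative times. It tends to $o$ at $-\infty$. A solution driven by $h$ which lies in $B$ at all large times tends to $o$ at $+\infty$.
\end{lem}

\Proof
Choose a norm on $\R^m$ with $|e^{t\nabla b(o)}|\le e^{-ct}$, and let $B$ be a small closed ball around $o$. If $a$ is small, Proposition \ref{prop.ito} shows that the solution maps over intervals of length between $1$ and $2$ are uniform contractions of $B$ into itself, and that the solutions stay in $D$ meanwhile. This proves (1).

Letting $s\to-\infty$ gives existence and uniqueness of $y^h$. The limits follow from the bound $|\Phi(v,X)-o|\le e^{-c}|v-o|+C|X|_{[0,1]}$, valid for $v\in B$ and $|X|_{[0,1]}\le a$.
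\QED

In particular, the condition $h\in\cE$ makes sense for all $h\in\cK$. The next lemma shows that a noise of bounded cost consists of finitely many bursts, and that the solution returns to $o$ unless one of the bursts lies in $\cE$.

\begin{lem}\label{lem.track}
Let $\omega_j=X_j+h_j$, where $(h_j)$ is bounded in $\cH$ and $|X_j|\to0$. Let $l_j\le L_j\le\infty$ with $l_j\to\infty$ and $|\omega_j|_{[0,l_j]}\le a$. Let $Y^j$ be a solution driven by $\omega_j$ with $Y^j_0\in B$. Assume that no sequence $\theta_{t_j}h_j$ with $l_j/2\le t_j\le L_j$ has a weak limit point in $\cE$.

Then, along a subsequence, $Y^j$ stays in $D$ on $[0,L_j]$. Moreover, $Y^j_t\in B$ and $|\omega_j|_{[t,t+1]}\le a$ for all $t\in[0,L_j]$ outside a bounded number of unit intervals.
\end{lem}

\Proof
Call $t\in[0,L_j]$ active if $|\omega_j|_{[t,t+1]}>a$. By (\ref{tri}) and compactness of the restriction map, there are unit vectors $e_1,\dots,e_n\in\cH$ and $a'>0$ such that $\max_i|\la\theta_th_j,e_i\ra|\ge a'$ for all large $j$ and all active $t$. For any $N$, the shifts of $e_i$ by $N$ sufficiently separated times are almost orthonormal. If these times are active, Bessel's inequality gives $Na'^2\le2n\sup_j\|h_j\|^2$. Hence a bounded number of unit intervals covers the active times.

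Pass to a subsequence. We find $R>0$ and active times $c_j^1<\dots<c_j^r$ $(r\ge0)$, whose mutual distances tend to infinity, such that every active time is at distance less than $R$ from one of them. We may also assume that $\theta_{c_j^i}h_j\to h^i$ weakly. Since $c_j^i\ge l_j-1$, we have $h^i\notin\cE$. Enlarge $R$ so that $y^{h^i}_R$ is interior to $B$ for each $i$.

Set $s_j^1=0$ and $s_j^{i+1}=c_j^i+R$, and suppose that $Y^j$ lies in $B$ at time $s_j^i$. By Lemma \ref{lem.stable}, it stays in $D$ on $[s_j^i,c_j^i-R]$ and in $B$ on $[s_j^i+1,c_j^i-R]$. By Proposition \ref{prop.ito}, the paths $Y^j(c_j^i+\cdot)$ are relatively compact for locally uniform convergence, and every limit is a solution driven by $h^i$. Such a limit lies in $B$ before time $-R$, so it equals $y^{h^i}$. Thus, for large $j$, $Y^j$ stays in $D$ on $[c_j^i-R,c_j^i+R]$ and lies in $B$ at time $s_j^{i+1}$. We conclude by induction on $i$, using Lemma \ref{lem.stable} once more after time $s_j^{r+1}$.
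\QED

We also need a decoupling inequality that remains accurate for exponentially rare events. The correlation bound in its proof is of the type obtained by Norros and Saksman \cite{ns}.

\begin{lem}\label{lem.dec}
Let the events $E$ and $E'$ be determined by the increments of $w$ in $(-L,L)$ and in $(-\infty,-R)$, respectively. There is a constant $C_H$ such that, if $\rho=C_H(L/R)^{1-H}<1$, then
\[
\bigl(\PP(E)\PP(E')\bigr)^{1/(1-\rho)}\le\PP(E\cap E')\le\bigl(\PP(E)\PP(E')\bigr)^{1/(1+\rho)} .
\]
\end{lem}

\Proof
We first show that correlations between the two Gaussian spaces are at most $\rho$. For this we may take $d=1$, $L=1$ and $R\ge16$. Write $w(f)=\int f\,dw$. By duality and scaling, if $\psi\in C^1$ is supported in $[-2\lambda,2\lambda]$, then
\begin{equation}\label{dual}
\Bigl|\int f\psi\Bigr|\le C\lambda^{1-H}\bigl(\|\psi\|_\infty+\lambda\|\psi'\|_\infty\bigr)\|w(f)\|_{L^2}.
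\end{equation}
Let $f_1\in C_c^\infty(-1,1)$ and $f_2\in C_c^\infty(-\infty,-R)$ satisfy $\|w(f_i)\|_{L^2}=1$. Then
\[
\E[w(f_1)w(f_2)]=H(2H-1)\int f_2F,\qquad F(s)=\int f_1(t)|t-s|^{2H-2}dt .
\]
By (\ref{dual}) with $\lambda=1$, we have $|F(s)|+|sF'(s)|\le C|s|^{2H-2}$ for $|s|\ge4$. Split $F$ by a dyadic partition of unity and apply (\ref{dual}) to each piece. The covariance is then at most $C\sum_{2^n\ge R/2}2^{n(H-1)}\le CR^{H-1}$ in absolute value.

Hence the projection $P$ from one Gaussian space to the other has norm at most $\rho$. The conditional expectation between the two $\sigma$-fields is its second quantization $\Gamma(P)=\Gamma(P/\rho)\Gamma(\rho)$. Here $\Gamma(P/\rho)$ is a measure preserving Markov operator. For $F_1,F_2\ge0$, the inequalities of Nelson \cite{ne} and Borell \cite{bor} state that
\[
\|F_1\|_{1-\rho}\|F_2\|_{1-\rho}\le\E[F_1\,\Gamma(\rho)F_2]\le\|F_1\|_{1+\rho}\|F_2\|_{1+\rho}.
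\]
By Jensen's inequality the same bounds hold for $\Gamma(P)$. Apply them to indicator functions.
\QED

\section{A stochastic Taylor-like expansion around the instanton}

In this section we assume (H1) and (H2), and write $y=y^\gamma$.

\subsection{Construction of the separating function}

We begin near the saddle. Let $M=\exp\nabla b(z)$, and let ${\bf e}$ be its unstable eigenvector, directed along the branch that leaves $\overline D$. Write $v=v^u{\bf e}+v^s$, with $v^s$ in the stable subspace. We give that subspace a norm for which $M$ is a strict contraction, and set $\cC_\pm=\{v\mid\pm v^u\ge|v^s|\}$.

There are $1<\mu<\mu'$ and a convex neighbourhood ${\cal U}$ of $M$ whose elements preserve each cone $\cC_\pm$ and, on it, multiply $|v^u|$ by a factor in $[\mu,\mu']$. Choose $\eta>0$ and a closed ball $N$ around $z$ which contains no complete orbit of $b$ other than $z$. We take them so small that, for $v\in N$ and $|X|\le\eta$, we have $\partial_v\Phi(v,X)\in{\cal U}$ and the solution from $v$ stays in $D$ on $[0,1]$. Put
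\[
Z_\pm(r)=\{z+v\mid v\in\cC_\pm,\ r\le|v^u|\le\mu'r\}.
\]

Fix a small $r_0$. For $r<r_0$, the iterates of a point of $Z_\pm(r)$ under $\Phi(\cdot,0)$ remain in $z+\cC_\pm$ until they enter $Z_\pm(r_0)$. As $r\to0$, the entrance points accumulate only at points whose backward iterates tend to $z$ inside $z+\cC_\pm$. These points lie on the corresponding branch of the unstable manifold.

Now the conditions ``the orbit leaves $\overline D$'' and ``the orbit stays in $D$ and tends to $o$'' are both open. So for some small $r$, which we fix, the first holds on $Z_+=Z_+(r)$ and the second on $Z_-=Z_-(r)$. By compactness, after decreasing $\eta$, we obtain $T_0$ with the following property.

\medskip\noindent
$(\ast)$ A solution which starts within distance $\eta$ of $Z_+$, and is driven by $X$ with $|X|_{[0,\infty)}\le\eta$, leaves $\overline D$ by time $T_0$. With $Z_-$ in place of $Z_+$, it reaches $B$ by time $T_0$ without leaving $D$.

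\medskip
We may assume that $\eta\le a$, and that $N$ contains the $\eta$-neighbourhood of $\{z+v\mid v\in\cC_\pm,\ |v^u|\le\mu'r\}$. We now replace $\gamma$ by a shift for which $\sup_{t\ge0}|y_t-z|$ and $[\gamma]_{[0,\infty)}$ are much smaller than $\eta$, and small enough for the next proof.

Set $J_n=\partial_v\Phi(y_n,\theta_n\gamma)$. Let $\ell_\beta$ be the space of sequences $u:{\mathbb Z}\to\R^m$ with finite norm $\|u\|_\beta=\sup_ne^{-\beta|n|}|u_n|$. Define
\[
\cL(u,\vartheta)_n=u_{n+1}-J_nu_n+\vartheta\,{\bf e}\,1_{\{n=-1\}} .
\]

\begin{lem}\label{lem.lin}
For some $\beta_0>0$, the map $\cL:\ell_\beta\times\R\to\ell_\beta$ is an isomorphism for all $\beta\in[0,\beta_0]$.
\end{lem}

\Proof
Let $f\in\ell_0$. Since $J_n\to\exp\nabla b(o)$ as $n\to-\infty$, the recursion $\bar u_{n+1}=J_n\bar u_n+f_n$ has a unique bounded solution $(\bar u_n)_{n\le0}$. For $n\le-1$, the equations $\cL(u,\vartheta)_n=f_n$ say that $u_n=\bar u_n$ and $u_0=\bar u_0-\vartheta{\bf e}$. They prescribe $u_0^s$, and they determine $\vartheta$ once $u_0^u$ is known.

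On $n\ge0$, the recursion with prescribed $u_0^s$ has a unique bounded solution if $J_n\equiv M$: solve the stable part forwards and the unstable part backwards. The same holds when $\sup_{n\ge0}|J_n-M|$ is small, by a Neumann series. This settles $\beta=0$. Conjugation by the weights changes $\cL$ by $O(\beta)$ in operator norm.
\QED

For a rough path $X$ with $|X|$ small, we look for a sequence $(x_n)$ close to $(y_n)$ and a small number $\vartheta$ such that
\begin{equation}\label{shadow}
x_{n+1}=\Phi\bigl(x_n,\theta_n(X+\gamma)\bigr)-\vartheta\,{\bf e}\,1_{\{n=-1\}},\qquad n\in{\mathbb Z}.
\end{equation}
Thus $\vartheta$ is the size of the jump at time $0$ which keeps the solution near the instanton for ever.

Replace $X$ in (\ref{shadow}) by $sX+k$, where $|X|\le1$. By Proposition \ref{prop.ito}, this is a smooth equation for $(x-y,\vartheta)\in\ell_0\times\R$ with parameters $(s,k)\in\R\times\cK$, and its derivatives are bounded uniformly in $X$. Its linearization at the origin is $\cL$. The implicit function theorem therefore applies on neighbourhoods independent of $X$. It gives a unique small solution, which is smooth in $(s,k)$, with derivatives bounded uniformly in $X$.

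By uniqueness, $\vartheta$ depends only on the rough path $sX+k$. We denote it by $\Theta(sX+k)$. In particular, there is $\delta_0>0$ such that $\Theta(X)$ is defined for $|X|\le\delta_0$, and
\begin{equation}\label{close}
\sup_n|x_n-y_n|+|\Theta(X)|\le C|X| .
\end{equation}
Decreasing $\delta_0$, we may assume that $|X+\gamma|_{[0,\infty)}\le\eta$ and $\sup_{n\ge0}|x_n-z|\le\eta$.

\begin{prop}\label{prop.sep}
The following holds if $\delta_0$ is small. Let $|X|\le\delta_0$, and let $Y$ be a solution driven by $X+\gamma$. Suppose that $Y_{-s}\in B$ and $|\Theta(X)|\ge Ce^{-cs}$ for some $s\ge C$. Then $Y$ stays in $D$ on $[-s,0]$. At some time in $[0,C\log(1/|\Theta(X)|)]$, it lies outside $\overline D$ if $\Theta(X)>0$, and it reaches $B$ without having left $D$ if $\Theta(X)<0$.
\end{prop}

\Proof
Let $\hat Y$ be the solution on $(-\infty,0]$ through the points $x_n$, $n\le-1$. It is uniformly within $C\delta_0$ of $y$, and $\hat Y_0=x_0+\Theta(X){\bf e}$. There is a fixed $s_0$ such that $\hat Y$ lies in $B$ before time $-s_0$ and $|X+\gamma|_{(-\infty,-s_0]}\le a$. By Lemma \ref{lem.stable} and Proposition \ref{prop.ito}, $Y$ stays in $D$ on $[-s,-s_0]$, and $|Y-\hat Y|\le Ce^{-cs}$ on $[-s_0,0]$. So $Y$ stays in $D$ up to time $0$.

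Put $d_n=Y_n-x_n$ for $n\ge0$, and let $\pm$ be the sign of $\Theta(X)$. Then $d_0\in\cC_\pm$ and $|\Theta(X)|/2\le|d_0^u|<r$. As long as $d_n\in\cC_\pm$ and $|d_n^u|<r$, both $Y_n$ and $x_n$ lie in $N$, so that $d_{n+1}=M_nd_n$ with $M_n\in{\cal U}$. Therefore $z+d_n\in Z_\pm$ for some $n\le C\log(1/|\Theta(X)|)$, and $Y$ stays in $D$ until then. Now apply $(\ast)$.
\QED

\begin{cor}\label{cor.sep}
Let $h\in\cK$ with $[h-\gamma]$ small. Then $h\in\cE$ if and only if $\Theta(h-\gamma)\ge0$. If $\Theta(h-\gamma)=0$, then $y^h$ stays in $D$ and tends to $z$.
\end{cor}

\Proof
If $\Theta(h-\gamma)\ne0$, use Proposition \ref{prop.sep} with $s$ large, and then Lemma \ref{lem.stable}. If $\Theta(h-\gamma)=0$, then $y^h_n=x_n$ for all $n$, so $y^h$ is uniformly close to $y$. Every limit of $y^h(t+\cdot)$ as $t\to+\infty$ is a complete orbit of $b$ in $N$, and hence equals $z$.
\QED

\subsection{Estimates for the terms of the expansion}

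For $|X|<\infty$, set $\Theta_i(X)=\frac1{i!}\partial_s^i\Theta(sX)|_{s=0}$. Let $A$ be the Hessian at $0$ of the restriction of $\Theta$ to $\cH$, so that $\Theta_2(k)=\frac12\la Ak,k\ra$ for $k\in\cH$.

\begin{prop}\label{prop.taylor}
{\rm (1)} For $|X|\le\delta_0$, we have $|\Theta(X)-\Theta_1(X)-\Theta_2(X)|\le C|X|^3$.

\noindent{\rm (2)} For $i=1,2$, $\Theta_i$ extends to all $X$ with $|X|_*<\infty$. It is homogeneous of degree $i$, and
\[
|\Theta_i(X)|\le C|X|_*^i,\qquad|\Theta_i(X)-\Theta_i(X^{[L]})|\le Ce^{-cL}|X|_*^i .
\]

\noindent{\rm (3)} For such $X$ and for $k,k'\in\cH$,
\[
\Theta_1(X+k)=\Theta_1(X)+\Theta_1(k),\qquad
\Theta_2(X+k)=\Theta_2(X)+\Lambda(X,k)+\tfrac12\la Ak,k\ra .
\]
Here $\Lambda$ is linear in $k$ and odd in $X$, and $\Lambda(X+k',k)=\Lambda(X,k)+\la Ak,k'\ra$.
\end{prop}

\Proof
Assertion (1) is Taylor's formula for $s\mapsto\Theta(s|X|^{-1}X)$.

Differentiating (\ref{shadow}) gives $(u^i,\Theta_i(X))=\cL^{-1}f^i$, where
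\[
f^1_n=\partial_s\Phi\bigl(y_n,\theta_n(sX+\gamma)\bigr)\big|_{s=0},\qquad
f^2_n=\tfrac12\partial_s^2\Phi\bigl(y_n+su^1_n,\theta_n(sX+\gamma)\bigr)\big|_{s=0}.
\]
Write $\xi_n=|X|_{[n,n+1]}$ and $\beta=\beta_0/2$. By Proposition \ref{prop.ito}, $|f_n^1|\le C\xi_n$ and $|f_n^2|\le C(|u_n^1|+\xi_n)^2$. Hence, when $|X|_*<\infty$, the same formulas make sense with $f^1\in\ell_\beta$ and $f^2\in\ell_{2\beta}$. They define the extension and give the first bound.

Use a tilde for the quantities belonging to $X^{[L]}$. Let $\xi_n'=0$ if $[n,n+1]\subset[-L,L]$, and $\xi_n'=\xi_n$ otherwise. Then
\[
|f_n^1-\tilde f_n^1|\le C\xi_n',\qquad
|f_n^2-\tilde f_n^2|\le C(|u_n^1-\tilde u_n^1|+\xi_n')(|u_n^1|+|\tilde u_n^1|+\xi_n).
\]
Since $\sup_ne^{-\beta|n|}\xi_n'\le Ce^{-cL}|X|_*$, the second bound follows from Lemma \ref{lem.lin}.

If $|X|<\infty$, then (3) is the chain rule for the smooth function $(s,k)\mapsto\Theta(sX+k)$, with $\Lambda(X,k)=\partial_s\partial_t\Theta(sX+tk)|_{s=t=0}$. In general, apply this to $X^{[L]}$ and let $L\to\infty$, using (2).
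\QED

\begin{lem}\label{lem.zero}
After multiplying $\Theta$ by a positive constant, we have $\Theta_1(k)=\la\gamma,k\ra$ for $k\in\cH$. The operator $A$ is compact. The derivative $\zeta$ exists, is non-zero and orthogonal to $\gamma$, and satisfies $A\zeta-\zeta\in\R\gamma$.
\end{lem}

\Proof
We first show that $\nabla\Theta(0)\ne0$ in $\cH$. As $n\to-\infty$, the derivative of $\Phi(y_n,\cdot)$ at $\theta_n\gamma$ tends to the map $k\mapsto\int_0^1e^{(1-t)\nabla b(o)}\sigma(o)\,dk_t$. By (H1), this map sends the paths with $k'\in C_c^\infty(0,1)$ onto $\R^m$. So for a sufficiently negative $n$ there is $k\in\cH$, with $k'$ supported in $(n,n+1)$, such that $f_n^1=(J_{-1}\cdots J_{n+1})^{-1}{\bf e}$. The proof of Lemma \ref{lem.lin} then gives $\Theta_1(k)=1$.

By Corollary \ref{cor.sep}, $\gamma\ne0$ minimizes $\|h\|$ under the constraint $\Theta(h-\gamma)\ge0$. So $\nabla\Theta(0)$ is a positive multiple of $\gamma$, and we normalize it to be $\gamma$. By Proposition \ref{prop.taylor} (2), $\la Ak_j,k_j\ra\to0$ whenever $k_j\to0$ weakly. Hence the self-adjoint operator $A$ is compact.

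Put $v_t=\theta_t\gamma-\gamma$. Since $\theta_t\gamma$ is also a minimizer, for small $t$ we have
\[
\gamma+v_t=\|\gamma\|\,\nabla\Theta(v_t)/\|\nabla\Theta(v_t)\| .
\]
Thus $(I-PA)v_t=O(\|v_t\|^2)$, where $P$ is the projection onto $\gamma^\perp$. As $PA$ is compact, there are finitely many local vectors $g_i$ such that
\[
\|v\|\le C\|(I-PA)v\|+C\sum_i|\la g_i,v\ra|,\qquad v\in\cH .
\]
Since $\la g_i,v_t\ra=O(t)$, we get $\|v_t\|=O(t)$. A vector with a Lipschitz orbit under an orthogonal group lies in the domain of the generator. So $\zeta$ exists, $\zeta\perp\gamma$ and $PA\zeta=\zeta$. Finally, $\zeta\ne0$ because $\theta_t\gamma\to0$ weakly.
\QED

We keep this normalization, which changes only the constants in the earlier statements. On $\partial\cE=\{\gamma+k\mid\Theta(k)=0\}$ we have
\begin{equation}\label{hess}
\tfrac12\|\gamma+k\|^2=V+\tfrac12\la(I-A)k,k\ra+O(\|k\|^3).
\end{equation}
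So the Hessian in (H3) is the form $I-A$ on $\gamma^\perp$. This proves the assertions made just before (H3).

Let $\cG\subset\cH$ be a closed subspace of finite codimension, with projection $P_\cG$. Let $w^\cG=w-\sum_i\la n_i,w\ra n_i$, where $(n_i)$ is an orthonormal basis of $\cG^\perp$. This Gaussian process has Cameron--Martin space $\cG$. By (\ref{tri}), its lift $W^\cG$ satisfies (\ref{fern}).

\begin{lem}\label{lem.chaos}
Let $(e_j)$ be an orthonormal basis of $\cG$ with $P_\cG Ae_j=\alpha_je_j$, and put $\chi_j=\la e_j,w\ra$. Then $\sum_j\alpha_j^2<\infty$. For each $k\in\cH$ we have, almost surely,
\[
\Theta_1(W^\cG)=\la P_\cG\gamma,w\ra,\qquad\Lambda(W^\cG,k)=\la P_\cG Ak,w\ra,
\]
\[
\Theta_2(W^\cG)=\E[\Theta_2(W^\cG)]+\tfrac12\sum_j\alpha_j(\chi_j^2-1).
\]
\end{lem}

\Proof
In each of the first two identities, the difference of the two sides is an odd function of $w^\cG$. By Proposition \ref{prop.taylor} (3) it is invariant under translations by $\cG$. By the zero-one law it is constant, and so it vanishes.

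Let $\cG_n$ be the orthogonal complement of $e_1,\dots,e_n$ in $\cG$. Then $\Lambda(W^{\cG_n},e_j)=0$ for $j\le n$, and therefore
\[
\Theta_2(W^\cG)=\Theta_2(W^{\cG_n})+\tfrac12\sum_{j\le n}\alpha_j\chi_j^2 .
\]
The first term on the right is independent of $\chi_1,\dots,\chi_n$. Since $\Theta_2(W^\cG)\in L^2$, the rest follows by conditioning on these variables and letting $n\to\infty$.
\QED

From now on we also assume (H3). Write $W^\perp=W^\cG$ for $\cG=\{\gamma,\zeta\}^\perp$. In this case $\alpha_j=a_j<1$. Define
\begin{equation}\label{c0}
c_0=\E[\Theta_2(W^\perp)].
\end{equation}
By Lemma \ref{lem.chaos}, the constant (\ref{K}) equals
\begin{equation}\label{K2}
K=\frac{\|\zeta\|}{2\pi\|\gamma\|}\,\E\bigl[\exp\Theta_2(W^\perp)\bigr].
\end{equation}
If $\sigma$ is constant, then $\Theta_2$ is a quadratic form, continuous for the norm $|\cdot|_*$. By the It\^o--Nisio theorem, $\sum_j\chi_je_j$ converges to $W^\perp$ in mean square for this norm, in any order of summation. So $c_0=\frac12\sum_ja_j$, the series converges absolutely, and (\ref{K}) becomes (\ref{Kadd}).

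\section{Laplace approximation for the escape rate}

\subsection{Attempts to escape}

Fix a local unit vector $g$ with $\la g,\gamma\ra=0$ and $\la g,\zeta\ra\ne0$. Let $\delta\in(0,\delta_0)$ be small and independent of $\ve$. Set $L=\lceil1/\ve\rceil$ and $\omega=\ve W$. We call $t\in\R$ an {\it attempt} if
\[
\la g,\theta_t\omega\ra=0\qquad\text{and}\qquad|\theta_t\omega-\gamma|_{[-L,L]}\le\delta .
\]
The second condition says that the noise around time $t$ resembles $\gamma$, and the first fixes the time shift. The {\it score} of the attempt is $\Theta\bigl((\theta_t\omega-\gamma)^{[L]}\bigr)$. An attempt is {\it successful} if its score exceeds $\ve^3$, {\it failed} if its score is below $-\ve^3$, and {\it undecided} otherwise.

\begin{lem}\label{lem.two}
If $\delta$ and then $\ve$ are small, distinct attempts are at distance at least $L/2$. For any integers $n\ne n'$, the probability that both $[n,n+1)$ and $[n',n'+1)$ contain an attempt is at most $e^{-3V/(2\ve^2)}$.
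\end{lem}

\Proof
Choose $s_1>0$ such that $\la g,\theta_s\zeta\ra\ne0$ for $|s|\le s_1$. Since $\theta_s\gamma\to0$ weakly, $\gamma$ is not periodic, and $\sup_{|s|\ge s_1}\la\gamma,\theta_s\gamma\ra<\|\gamma\|^2$. So there is a local unit vector $g_0$, close to $\gamma/\|\gamma\|$, with
\[
\la g_0,\gamma\ra>\max\Bigl\{0.9\|\gamma\|,\ \sup_{|s|\ge s_1}\la g_0,\theta_s\gamma\ra\Bigr\}.
\]
Let $t$ be an attempt. For $|s|\le s_1$, the derivative of $\la g,\theta_{t+s}\omega\ra$ is $\la g,\theta_s\zeta\ra+O(\delta)\ne0$. So there is no other attempt within distance $s_1$. For $|s|\le L/2$ we have $\la g_0,\theta_{t+s}\omega\ra=\la g_0,\theta_s\gamma\ra+O(\delta)$, while an attempt at $t+s$ requires the value $\la g_0,\gamma\ra+O(\delta)$. This excludes $s_1\le|s|\le L/2$.

At two attempts $t,t'$ we have $\la g_0,\theta_tw\ra+\la g_0,\theta_{t'}w\ra\ge1.8\|\gamma\|/\ve$. We may assume $|n-n'|\ge L/2-1$. On $[n,n+1]\times[n',n'+1]$, the left side is a Gaussian field with variance at most $2+o(1)$ and bounded expected supremum. By Gaussian concentration, the probability in question is at most $\exp(-(1.62V+o(1))/\ve^2)$.
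\QED

\subsection{The frequency of successful attempts}

Let $\nu_\ve(\alpha)$ be the expected number of attempts in $[0,1)$ with score greater than $\alpha$.

\begin{thm}\label{thm.rate}
If $\delta$ is small and $|\alpha_\ve|\le2\ve^3$, then $\nu_\ve(\alpha_\ve)=(K+o(1))\,e^{-V/\ve^2}$ as $\ve\searrow0$.
\end{thm}

\Proof
The constants $C$ in this proof do not depend on $\delta$.

{\bf Step 1:} {\it An exact formula.} Let $g'$ be the local vector with $\frac d{dt}\la g,\theta_t\cdot\ra=\la g',\theta_t\cdot\ra$, so that $\la g',\gamma\ra=\la g,\zeta\ra$. The process $\la g,\theta_tw\ra$ is smooth, stationary and Gaussian, with unit variance. Put $\bar w=w-\la g,w\ra g$. The weighted Rice formula \cite[Theorem 6.4]{aw} gives
\[
\E\Bigl[\sum_{t\in[0,1):\ \la g,\theta_tw\ra=0}F(\theta_tw)\Bigr]
=(2\pi)^{-1/2}\,\E\bigl[|\la g',\bar w\ra|\,F(\bar w)\bigr]
\]
for bounded continuous $F$ on $C(\R,\R^d)$. Both sides are integrals against finite measures, so the formula holds for bounded Borel $F$. We apply it to the indicator function which defines $\nu_\ve(\alpha_\ve)$.

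Since $\gamma\perp g$, the Cameron--Martin theorem lets us shift $\bar w$ by $\gamma/\ve$. This produces the factor $\exp(-V/\ve^2-\la\gamma,w\ra/\ve)$. Let $W^\circ=W^\cG$ for $\cG=\{g,\gamma\}^\perp$. The variable $\la\gamma,w\ra$ is independent of $W^\circ$ and has variance $\|\gamma\|^2$. Writing it as $\ve s$, we obtain
\begin{equation}\label{exact}
\nu_\ve(\alpha_\ve)=\frac{e^{-V/\ve^2}}{2\pi\|\gamma\|}\,\E[I_\ve],\qquad
I_\ve=\int_{\Sigma_\ve}\bigl|\la g,\zeta\ra+\ve\la g',X\ra\bigr|\,e^{-s-\ve^2s^2/(2\|\gamma\|^2)}\,ds .
\end{equation}
Here $X=W^\circ+\ve s\gamma/\|\gamma\|^2$, and $\Sigma_\ve$ is the set of $s\in\R$ such that
\[
\ve|X|_{[-L,L]}\le\delta,\qquad\Theta(\ve X^{[L]})>\alpha_\ve .
\]
On $\Sigma_\ve$ the first factor of the integrand is bounded, so $I_\ve\le C\ve^{-1}e^{V/\ve^2}$. By (\ref{fern}), the event $|W^\circ|_*>\ve^{-2}$ contributes $o(1)$ to $\E[I_\ve]$. We redefine $I_\ve$ to be $0$ on this event.

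{\bf Step 2:} {\it Expansion of the constraint.} By Lemma \ref{lem.chaos}, $\Theta_1(X)=\ve s$. For $s\in\Sigma_\ve$, Proposition \ref{prop.taylor} (2) gives
\[
\ve|s|\le C\delta/\ve+Ce^{-cL}(\ve^{-2}+\ve|s|).
\]
So $\ve^2|s|\le C\delta$ and $|X|_*\le C\ve^{-2}$ when $\ve$ is small. Let $\chi=\Lambda(W^\circ,\gamma)/\|\gamma\|^2$, which is a Gaussian variable. Whenever $\ve|X|_{[-L,L]}\le\delta$, the same bounds hold and Proposition \ref{prop.taylor} yields
\begin{equation}\label{constraint}
\ve^{-2}\Theta(\ve X^{[L]})=s+\Theta_2(W^\circ)+\ve s\chi+O\bigl(\ve^2s^2+\ve|X|^3_{[-L,L]}+\ve\bigr).
\end{equation}

Put $m_\ve=|W^\circ|_{[-L,L]}$ and $R_\ve=\min(\ve m_\ve^3,\delta m_\ve^2)$. On $\Sigma_\ve$ we have
\[
\ve^2s^2\le C\delta|s|,\qquad|\ve s\chi|\le C\sqrt\delta\,(|s|+\chi^2),\qquad
\ve|X|^3_{[-L,L]}\le CR_\ve+C\delta^2|s| .
\]
For the last bound, use $|X|_{[-L,L]}\le C\max(m_\ve,\ve|s|)$ and $\ve|X|_{[-L,L]}\le\delta$, and distinguish the two values of the maximum. Hence every negative $s\in\Sigma_\ve$ satisfies
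\begin{equation}\label{lower}
|s|\le\Xi_\ve:=(1-C\sqrt\delta)^{-1}\bigl(\Theta_2(W^\circ)^++C\sqrt\delta\,\chi^2+CR_\ve+1\bigr).
\end{equation}
In particular, $I_\ve\le Ce^{\Xi_\ve}$.

By (\ref{fern}) and the Borel--Cantelli lemma, $m_\ve=O(\sqrt{\log L})$ almost surely. So $\Xi_\ve$ remains bounded, and for each fixed $s$ the right side of (\ref{constraint}) tends to $s+\Theta_2(W^\circ)$. Dominated convergence gives, almost surely,
\[
I_\ve\longrightarrow|\la g,\zeta\ra|\int_{-\Theta_2(W^\circ)}^\infty e^{-s}ds=|\la g,\zeta\ra|\exp\Theta_2(W^\circ).
\]

{\bf Step 3:} {\it Uniform integrability.} The subspace $\cG\subset\gamma^\perp$ does not contain $\zeta$. By (H3), the eigenvalues of the compact operator $P_\cG AP_\cG$ are therefore less than $1$. By Lemma \ref{lem.chaos}, $\exp(\lambda\Theta_2(W^\circ))$ is integrable for some $\lambda>1$.

Next, $R_\ve\le1$ unless $m_\ve>\ve^{-1/3}$, and always $R_\ve\le\delta m_\ve^2$. So for any given $\lambda'$, (\ref{fern}) shows that $\sup_\ve\E[e^{\lambda'R_\ve}]<\infty$ once $\delta$ is small. Likewise $\E[e^{\lambda'\sqrt\delta\chi^2}]<\infty$. By (\ref{lower}) and H\"older's inequality, for small $\delta$ the family $(I_\ve)$ is bounded in $L^{\lambda''}$ for some $\lambda''>1$. Thus
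\[
\E[I_\ve]\longrightarrow|\la g,\zeta\ra|\,\E[\exp\Theta_2(W^\circ)].
\]

{\bf Step 4:} {\it Removing $g$.} In view of (\ref{K2}), it remains to prove
\begin{equation}\label{slice}
|\la g,\zeta\ra|\,\E[\exp\Theta_2(W^\circ)]=\|\zeta\|\,\E[\exp\Theta_2(W^\perp)].
\end{equation}
This is trivial if $g$ and $\zeta$ are parallel. Otherwise they span a plane $\Pi\subset\gamma^\perp$. Let $W'$ be the lift belonging to $\{\gamma,g,\zeta\}^\perp$. For $v\in\Pi$,
\[
\Theta_2(W'+v)-\tfrac12\|v\|^2=\Theta_2(W')+\Lambda(W',v)-\tfrac12\la(I-A)v,v\ra .
\]
By Lemmas \ref{lem.zero} and \ref{lem.chaos}, this expression is unchanged when a multiple of $\zeta$ is added to $v$. Given $W'$, the two expectations in (\ref{slice}) are $(2\pi)^{-1/2}$ times the integrals of its exponential over the lines $\Pi\cap g^\perp$ and $\Pi\cap\zeta^\perp$. Projection along $\zeta$ maps the first line onto the second and multiplies lengths by $|\la g,\zeta\ra|/\|\zeta\|$. This proves (\ref{slice}).
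\QED

\section{The law of the exit time}

\subsection{The first successful attempt}

Fix $\delta$ as in Section 4. Let $S$ be the first successful attempt in $[0,\infty)$, and let $\kappa=\nu_\ve(\ve^3)$.

\begin{prop}\label{prop.exp}
For every $t\ge0$, $\PP(\kappa S>t)\to e^{-t}$ as $\ve\searrow0$.
\end{prop}

\Proof
Let $E_n$ be the event that $[n,n+1)$ contains a successful attempt. By Lemma \ref{lem.two} and stationarity, $\PP(E_n)=\kappa$. Put $u_n=\PP(S\ge n)$, so that $u_n-u_{n+1}=\PP(E_n\cap\{S\ge n\})$ for $n\ge0$. Let $R=L^k$, where the integer $k$ satisfies $(k-1)(1-H)\ge3$. By Lemma \ref{lem.two} and Theorem \ref{thm.rate},
\[
0\le\PP(E_n\cap\{S\ge n-R\})-(u_n-u_{n+1})\le Re^{-3V/(2\ve^2)}=o(\kappa).
\]
The event $E_n$ is determined by the increments in $(n-2L,n+2L)$, and $\{S\ge n-R\}$ by those before $n-R/2$. So Lemma \ref{lem.dec} applies with $\rho=O(\ve^3)$. We have $\kappa^{O(\rho)}\to1$, and $u^{1+O(\rho)}-u\to0$ uniformly in $u\in[0,1]$. Also $0\le u_{n-R}-u_n\le R\kappa\to0$. Consequently
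\[
u_{n+1}=(1-\kappa)u_n+o(\kappa)
\]
uniformly in $n\ge0$. Since $u_0=1$, this gives $u_n=(1-\kappa)^n+o(1)$, again uniformly.
\QED

\subsection{Proof of Theorem \ref{thm.main}}

Fix $t>0$ and put $T=t/\kappa$. Let $\Omega_\ve$ be the event on which the following three conditions hold.
\begin{enumerate}
\item[(G1)] $|\omega|_{[-L,3L]}\le\sqrt\ve$.
\item[(G2)] There is no undecided attempt in $[0,T+L]$.
\item[(G3)] For each $s\in[0,T]$ there is $h\in\cH$ with $\frac12\|h\|^2\le V+\ve$ and $|\theta_s\omega-h|_{[-4L,4L]}\le\sqrt\ve$.
\end{enumerate}

We claim that $\PP(\Omega_\ve)\to1$. For (G1), use (\ref{fern}). The expected number of undecided attempts per unit time is at most $\nu_\ve(-2\ve^3)-\nu_\ve(\ve^3)=o(\kappa)$, which handles (G2).

For (G3), it is enough to treat integers $s$, with $5L$ in place of $4L$. The set $\{|W|_{[-5L,5L]}\le\ve^{-1/2}\}$ has probability at least $1/2$. By the Gaussian isoperimetric inequality, its enlargement by the ball of radius $r$ in $\cH$ has probability at least $1-e^{-r^2/2}$. Take $r^2=2(V+\ve)/\ve^2$. Then (G3) fails with probability at most $(T+1)e^{-V/\ve^2-1/\ve}$, which tends to $0$.

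The rest of the argument is deterministic. Put $l=\sqrt L$. Call a time $s$ {\it safe} if
\[
\tau_\ve>s,\qquad Y^{(\ve)}_s\in B,\qquad|\omega|_{[s,s+l]}\le a .
\]

\begin{lem}\label{lem.safe}
For all small $\ve$, the following holds on $\Omega_\ve$. If $s\in[0,T]$ is safe, then $[s+1,s+L/4]$ contains either a safe time, or a successful attempt $s'$ with $\tau_\ve>s'$.
\end{lem}

\Proof
Suppose there are counterexamples along a sequence $\ve_j\to0$. Shift time so that $s=0$. By (G3), on $[-4L_j,4L_j]$ the noise is $\omega_j=X_j+h_j$, where $|X_j|\to0$ and $\limsup\frac12\|h_j\|^2\le V$.

First suppose that no sequence $\theta_{t_j}h_j$ with $t_j\in[l_j/2,L_j/8]$ has a weak limit point in $\cE$. Apply Lemma \ref{lem.track} on $[0,L_j/8]$. Since $l_j=o(L_j)$, some interval of length $l_j$ in $[1,L_j/8]$ avoids the exceptional unit intervals. Its left end is safe, which is a contradiction.

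So, along a subsequence, $\theta_{t_j}h_j\to h\in\cE$ weakly for some such $t_j$. Then $\|h\|^2\ge2V\ge\limsup\|h_j\|^2$. Hence the convergence is strong and $h$ is a minimizer. By (H2), after adding a constant to $t_j$, we have $\theta_{t_j}h_j\to\gamma$ in $\cH$.

The functions $u\mapsto\la g,\theta_{t_j+u}\omega_j\ra$ converge locally uniformly to $\la g,\theta_u\gamma\ra$, which changes sign at $u=0$. After changing $t_j$ by $o(1)$, we may assume that $\la g,\theta_{t_j}\omega_j\ra=0$. By (\ref{tri}), $|\theta_{t_j}\omega_j-\gamma|_{[-L_j,L_j]}\to0$. So $t_j\in[l_j/3,L_j/7]$ is an attempt, and by (G2) its score exceeds $\ve_j^3$ in absolute value.

Since $e^{-cl_j/3}=o(\ve_j^3)$ and $\log(1/\ve_j)=o(L_j)$, Proposition \ref{prop.sep} applies with $X=(\theta_{t_j}\omega_j-\gamma)^{[L_j]}$. It shows that the solution stays in $D$ up to time $t_j$. If the attempt is successful, the second alternative holds. If it has failed, the solution reaches $B$ at a time in $[t_j,t_j+C\log(1/\ve_j)]$ without leaving $D$. That time is safe, because $|\omega_j|_{[t_j,t_j+L_j]}\le\eta\le a$. Both cases contradict the choice of the sequence.
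\QED

Work on $\Omega_\ve$, with $\ve$ small. By (G1) and the assumption on $x$, there is a safe time in $[0,L]$. Also $S\ge2L$, because $\la g_0,\theta_s\omega\ra\ge0.9\|\gamma\|$ at every attempt $s$.

Lemma \ref{lem.safe} produces safe times with gaps between $1$ and $L/4$. They continue until they pass $T$, or until they come within $L/4$ of a successful attempt $s'\ge S$ with $\tau_\ve>s'$. Therefore
\[
\tau_\ve>\min(S,T).
\]
If $S\le T$, one of these safe times lies in $[S-L,S-L/2]$. Proposition \ref{prop.sep}, applied at the attempt $S$, then gives $\tau_\ve\le S+L$. Thus
\[
\PP(S>T)-o(1)\le\PP(\tau_\ve>T)\le\PP(S>T-L)+o(1).
\]
Since $\kappa L\to0$, Proposition \ref{prop.exp} shows that $\PP(\kappa\tau_\ve>t)\to e^{-t}$. By Theorem \ref{thm.rate}, $\kappa=(K+o(1))e^{-V/\ve^2}$. This proves Theorem \ref{thm.main}.

\subsection{Proof of Theorem \ref{thm.FW}}

Let $\beta>0$ be small. For the lower bound we may assume $2\beta<V$. Take $T=e^{(V-2\beta)/\ve^2}$, drop (G2), and replace $V+\ve$ by $V-\beta$ in (G3). The resulting event still has probability tending to $1$. In the proof of Lemma \ref{lem.safe}, no weak limit can now lie in $\cE$. So the safe times continue beyond $T$, and $\tau_\ve>T$.

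For the upper bound, note that the orbits of $b$ from $\overline D$ enter the interior of $B$ within a bounded time. So any $y^h$ which stays in $D$ tends to $o$. Hence there is $h\in\cH$ with $\frac12\|h\|^2<V+\beta$ and $y^h_0\in\partial D$. Since $\sigma$ has rank $m$ there, the derivative of $y_0^h$ with respect to perturbations $k$ with $k'\in C_c^\infty(-1,0)$ is onto. As $\partial D=\partial\overline D$, we may assume that $y^h_0\notin\overline D$.

By Lemma \ref{lem.stable}, there is $T_1$ such that every solution driven by $h$ which lies in $\overline D$ at time $-T_1$ lies outside $\overline D$ at time $0$. By compactness, for some $\beta'>0$ the same is true with $\omega$ in place of $h$ on the event $E=\{|\omega-h|_{[-T_1,0]}\le\beta'\}$. The Cameron--Martin theorem gives $\PP(E)\ge e^{-(V+2\beta)/\ve^2}$ for small $\ve$.

Let $v_n$ be the probability that none of the shifts of $E$ by $R,2R,\dots,nR$ occurs, where $R>T_1$ is a large constant. Then $\PP(\tau_\ve>nR)\le v_n$. By Lemma \ref{lem.dec},
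\[
v_n-v_{n+1}\ge e^{-(V+3\beta)/\ve^2}v_n^2 ,
\]
and hence $v_n\le n^{-1}e^{(V+3\beta)/\ve^2}$. Taking $n=\lceil e^{(V+4\beta)/\ve^2}\rceil$ completes the proof.

\section{Application to gradient systems}

We finish by checking our conditions for the systems to which (\ref{kramers}) applies.

\begin{prop}\label{prop.ex}
Let $\sigma={\rm Id}$ and $b=-\nabla U$, and assume {\rm (H1)}. Let $G$ be the component of $\{U<U(z)\}$ containing $o$. Suppose that $\overline G$ is a compact subset of $D$, and that $o$ and $z$ are the only critical points of $U$ in it. Then {\rm (H2)} and {\rm (H3)} hold for all $H$ in a neighbourhood of $1/2$.
\end{prop}

\Proof
First let $H=1/2$. For $y=y^h$ we have $h'=y'+\nabla U(y)$, so that
\begin{equation}\label{square}
\frac12\int_{-\infty}^t|h'|^2=2\bigl(U(y_t)-U(o)\bigr)+\frac12\int_{-\infty}^t|y'-\nabla U(y)|^2 .
\end{equation}
Let $h\in\cE$ with $\frac12\|h\|^2\le2(U(z)-U(o))$. If $y$ first reached $\partial G$ at a finite time, then $y'=\nabla U(y)$ before that time and $h'=0$ after it. The path would then retrace itself back to $o$, which is impossible for $h\in\cE$. So $y$ stays in $G$.

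From $\frac d{dt}U(y)\le\frac12(|h'|^2-|\nabla U(y)|^2)$ we get $\nabla U(y)\in L^2$. As $y$ is uniformly continuous, it tends to a critical point, which must be $z$. By (\ref{square}), $y'=\nabla U(y)$. Thus $y$ is the time reversal of the branch from $z$ to $o$. Conversely, this path has cost $2(U(z)-U(o))$. This proves (H2).

Let $k$ be in the kernel of the Hessian. Take a smooth curve $h(s)$ in $\partial\cE$ through $\gamma$ with tangent $k$. By the construction of $\Theta$, the derivative $u=\partial_sy^{h(s)}|_{s=0}$ is bounded on $\R$. By Corollary \ref{cor.sep}, $y^{h(s)}$ tends to $z$. Compare (\ref{square}) for $t=\infty$ with (\ref{hess}), divide by $s^2$, and let $s\to0$. We find that $u'=\nabla^2U(y^\gamma)u$.

Since $\nabla^2U(z)$ is invertible with just one negative eigenvalue, the solutions of this equation which are bounded on $[0,\infty)$ form a line. As $k'=u'+\nabla^2U(y^\gamma)u$, the kernel is one-dimensional. This proves (H3).

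Now let $H$ vary, keeping $\gamma,V,g$ and $\Theta$ as defined for $H=1/2$. Let $I_H$ be the isometry from $L^2(\R,\R^d)$ onto the Cameron--Martin space which sends $f$ to the path $h$ with $\widehat{h'}=c_H^{-1/2}|\xi|^{1/2-H}\hat f$. It commutes with shifts. By dominated convergence in the Fourier variable, $I_H\to I_{1/2}$ in the operator norm from $L^2$ to $\cK$; recall that $\cK$ is now normed by oscillations.

We identify $L^2$ with the Brownian Cameron--Martin space through $I_{1/2}$, and put $\cE_H=I_H^{-1}\cE$. By Corollary \ref{cor.sep}, on a fixed ball around $\gamma$ we have $\cE_H=\{\Theta^H\ge0\}$, where $\Theta^H(f)=\Theta(I_Hf-\gamma)$. Moreover $\Theta^H\to\Theta^{1/2}$ in $C^2$ on this ball.

Near $\gamma$, the set $\{\Theta^H=0\}\cap g^\perp$ is therefore a graph over a small ball in $\{\gamma,g\}^\perp$. By (H3) for $H=1/2$, the function $\frac12\|f\|^2$ is uniformly convex in these coordinates when $H$ is near $1/2$. So it has a unique minimum point $f_H$ on the graph. This minimum is non-degenerate, and $f_H\to\gamma$ as $H\to1/2$.

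It remains to exclude competitors elsewhere. Let $H_j\to1/2$ and $f_j\in\cE_{H_j}$, with $\limsup\frac12\|f_j\|^2\le V$. Shift $f_j$ so that $\omega_j=I_{H_j}f_j$ satisfies $|\omega_j|_{(-\infty,j]}\le a$. We use Lemma \ref{lem.track} with
\[
h_j=I_{1/2}f_j,\qquad X_j=\omega_j-h_j,\qquad l_j=j,\qquad L_j=\infty .
\]
Its conclusion would contradict $\omega_j\in\cE$. So some shifts of the $f_j$ have a weak limit point in $\cE_{1/2}$. As in Lemma \ref{lem.safe}, along a subsequence suitable shifts then converge strongly to $\gamma$ and lie in $g^\perp$.

If $\Theta^{H_j}$ is positive at such a shift, multiplying it by a number slightly less than $1$ gives a point of the graph with smaller norm. Hence, for $H$ near $1/2$, the minimizers on $\cE_H$ are exactly the shifts of $f_H$. By Corollary \ref{cor.sep}, the corresponding path stays in $D$ and tends to $z$. This is (H2). The Hessian is positive definite on a hyperplane of the tangent space, which gives (H3).
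\QED

\begin{remark}
Formula (\ref{Kadd}) can be tested against (\ref{kramers}). Let $H=1/2$, $m=d=1$, $\sigma=1$, and $b(y)=y^2-1$ near $[-1,1]$. Then $\gamma'=2\cosh^{-2}t$ and $\|\zeta\|^2/\|\gamma\|^2=4/5$. By the Riccati substitution, $\partial\cE$ is locally the set of $h$ for which the lowest eigenvalue of $-d^2/dt^2-h'$ equals $-1$. Second order perturbation theory leads to Legendre's equation, and shows that the $a_j$ are the numbers $4/((n-1)(n+2))$, $n\ge3$. So $\prod_j(1-a_j)=1/5$ and $K=1/\pi$, which is Kramers' value.
\end{remark}

\end{document}
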